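\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\TV}{TV}

\title[Failure of Glimm's theorem for plane waves]
{Failure of Glimm's existence theorem for plane waves in magnetohydrodynamics and isotropic elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study plane waves with two transverse polarizations in ideal magnetohydrodynamics (MHD), isotropic nonlinear elasticity and Kerr optics, near a constant state with zero transverse field. These systems have a strictly convex entropy, but two characteristic speeds coincide at such a state. We prove that Glimm's existence theorem does not extend to them (in elasticity, for generic materials). There are compactly supported data of arbitrarily small total variation which admit no bounded entropy solution on any time interval, and this behavior is generic in $W^{1,1}$. The cause is an unlimited growth of classical solutions. Smooth data of arbitrarily small variation can produce arbitrarily large velocities before any shock has formed, and in MHD the solution can be brought arbitrarily close to any prescribed state. The proof repeatedly inserts two thin colliding rotational (Alfv\'en) pulses into a given solution. Before the collision the pulses are constructed exactly, by solving the equations sidewise. The collision itself is resolved on the scale of their thickness. A monotonicity property of the polarization angle shows that the pulses add a negligible amount to the initial variation.
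\end{abstract}

\keywords{Conservation laws, small total variation, nonexistence, magnetohydrodynamics, nonlinear elasticity, Alfv\'en waves.}
\subjclass[2020]{35L65, 35L45, 35B44, 76W05, 74J30}
\maketitle
\tableofcontents

\section{Introduction}

Glimm's theorem \cite{G} is the basic existence result for systems of conservation laws in one space dimension. It states that data of small total variation give rise to a global entropy solution whose oscillation and variation remain small. The theorem assumes strict hyperbolicity. Several classical systems of continuum physics violate this assumption at their most natural equilibria, because rotational symmetry forces the two transverse waves to travel with the same speed. This happens for a plasma whose magnetic field is parallel to the direction of propagation, for an undeformed isotropic solid, and for an isotropic dielectric at zero field.

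In this paper we show that the conclusion of Glimm's theorem is false at these equilibria. Plane waves in all three media are governed by
\begin{equation}\label{sys}
\begin{cases}
F_t-V_x=0, & x\in\R,\ t>0,\\
V_t-(\nabla W(F))_x=0,
\end{cases}
\qquad W(v,h)=\cW(v,q),\quad q=\tfrac12|h|^2.
\end{equation}
Here $F=(v,h)$ is the strain and $V=(u,w)$ is the velocity. The transverse components $h,w$ belong to $\C\simeq\R^2$. The longitudinal components $v,u$ belong to $\R^n$, where $n=1$, or $n=0$ if they are absent. The function $\cW$ is smooth, and $D^2W$ is positive definite on an open convex set $\mathcal D$ which is invariant under rotations of $h$. We write \eqref{sys} as $U_t+\cF(U)_x=0$ for
\[
U=(F,V)=(v,h,u,w)\in\Omega:=\mathcal D\times(\R^n\times\C).
\]
The energy $\eta=\frac12|V|^2+W(F)$ is a strictly convex entropy, with flux $-V\cdot\nabla W(F)$. We consider perturbations of a constant state with $h=0$. By Galilean invariance we take it to be
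\[
\bar U=(\bar v,0,0,0)\in\Omega .
\]

For strictly hyperbolic systems, Bianchini and Bressan \cite{BB} proved global existence for data of small variation without any condition on the characteristic fields. For rotationally degenerate systems, Freist\"uhler \cite{F1} solved the Riemann problem near the degenerate state. The Cauchy problem is understood for the model $h_t+(\phi(|h|)h)_x=0$; see Keyfitz and Kranzer \cite{KK}, Liu and Wang \cite{LW} and Freist\"uhler \cite{F2}. In that model the angle of $h$ is transported, so the variation of $h$ can grow where $|h|$ increases. The amplitude cannot grow, because $|h|$ solves a scalar conservation law. The resonant systems of Temple \cite{T} likewise have bounded solutions despite the growth of the variation. For the full equations of elasticity and MHD near $\bar U$, An, Chen and Yin \cite{ACY1,ACY2} extended the method of John \cite{J} and constructed classes of smooth solutions which stay small up to the formation of a shock.

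In the negative direction, Joly, M\'etivier and Rauch \cite{JMR} found resonant amplification in $3\times3$ systems for data of large variation. Jenssen \cite{Je} and Baiti and Jenssen \cite{BJ} constructed strictly hyperbolic systems with solutions that blow up in amplitude. The closest result to ours is that of Young and Szeliga \cite{YS}, who obtained blowup from data of arbitrarily small variation for a $3\times3$ system which is not uniformly hyperbolic. These blowup examples concern model systems chosen for the purpose. To our knowledge, it has remained undecided whether data of small variation near $\bar U$ yield bounded solutions of the physical systems \eqref{sys}.

\subsection{Characteristic speeds and physical examples}
Write $h=re^{i\theta}$, $m=\cW_q$ and $c=\sqrt m$. In the longitudinal, radial and angular directions, $D^2W$ has the block form $Q\oplus m$, where
\begin{equation}\label{Q}
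Q=\begin{pmatrix}\cW_{vv}&r\cW_{vq}\\ r\cW_{vq}&m+r^2\cW_{qq}\end{pmatrix},\qquad
\det(Q-m)=r^2\Delta,\qquad \Delta:=(\cW_{vv}-\cW_q)\cW_{qq}-\cW_{vq}^2 .
\end{equation}
For $n=0$ the first row and column are deleted and $\Delta:=\cW_{qq}$. The characteristic speeds are the rotational speeds $\pm c$ and the positive and negative square roots of the eigenvalues of $Q$. Thus $\pm c$ are multiple speeds when $h=0$. We assume that there is no other degeneracy nearby:
\begin{equation}\tag{A}\label{A}
\text{in some ball $\mathcal B\subset\Omega$ centered at $\bar U$, \eqref{sys} is strictly hyperbolic wherever $h\ne0$.}
\end{equation}
By \eqref{Q}, this holds if $\Delta\neq0$ at $\bar U$. Let $\cO$ be the connected component of the set of strictly hyperbolic states which contains $\mathcal B\cap\{h\ne0\}$. It is open, and membership in $\cO$ depends only on $(v,r)$. Part of our result also uses the coupling condition
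\begin{equation}\tag{B}\label{B}
n=0,\qquad\text{or}\qquad n=1\ \text{ and }\ \cW_{vq}\ne0\ \text{ in }\cO .
\end{equation}

\begin{itemize}
\item {\bf Ideal MHD.} Use the mass coordinate and normalize the longitudinal magnetic field to $1$. Then $v>0$ is the specific volume, $h/v$ is the transverse field, and $\cW=-\int^vp+q/v$, where the pressure satisfies $p'(v)<0$. Here $\cW_{vq}=-v^{-2}$ and $\Delta=-v^{-4}$. Hence \eqref{A} and \eqref{B} hold for every pressure law and every $\bar v$, and $\cO=\{v>0,\ h\ne0\}$.

\item {\bf Isotropic elasticity.} Here $F$ is the $x$-derivative of the displacement and $\bar U=0$. Condition \eqref{A} holds for generic elastic moduli, and so does \eqref{B} if $\mathcal D$ is a small ball. For example, the St.\ Venant--Kirchhoff material has $\cW=\frac{\lambda+2\mu}2(v+\frac12v^2+q)^2+\mu q$, so that $\cW_{vq}=\lambda+2\mu$ and $\Delta=-\mu(\lambda+2\mu)$ at $\bar U$.

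\item {\bf Kerr optics.} Here $n=0$, $h=(1+|E|^2)E$ is the electric displacement, $\nabla W=E$, and $w$ is the magnetic field rotated by a right angle. Since $m=(1+|E|^2)^{-1}$ has negative derivative in $q$, both conditions hold and $\cO=\{h\neq0\}$.
\end{itemize}

\subsection{Main results}
Our first theorem concerns classical solutions.

\begin{theorem}\label{thm1}
Assume \eqref{A} and let $\delta>0$.
\begin{enumerate}
\item[(i)] There are $T>0$ and a $C^\infty$ solution $U$ of \eqref{sys} on $[0,T]\times\R$ such that
\begin{equation}\label{small}
U(0,\cdot)-\bar U\in C_c^\infty(\R),\qquad \TV U(0,\cdot)<\delta,
\end{equation}
and $|w(T,0)|>1/\delta$.
\item[(ii)] If \eqref{B} also holds, then for every $U_*\in\cO$ there is a $C^\infty$ solution on some strip $[0,T]\times\R$ which satisfies \eqref{small} and $|U(T,0)-U_*|<\delta$.
\end{enumerate}
\end{theorem}

In MHD, therefore, an arbitrarily small disturbance of a uniform plasma can create arbitrarily large or arbitrarily small density, and arbitrarily large magnetic field and velocity, without forming a shock. By a dilation of $(t,x)$ one can either prescribe $T$ or make the data small in any $C^N$ norm.

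A \emph{bounded entropy solution} on $[0,T)$ with datum $U_0$ is a weak solution of the Cauchy problem which takes values in a compact subset of $\Omega$ and satisfies
\[
\int_0^T\!\!\int_\R\big(\eta(U)\psi_t-V\cdot\nabla W(F)\,\psi_x\big)\,dx\,dt+\int_\R\eta(U_0)\psi(0,x)\,dx\ge0
\]
for all nonnegative $\psi\in C_c^\infty([0,T)\times\R)$. Neither bounded variation nor smallness is required of $U$.

\begin{theorem}\label{thm2}
Assume \eqref{A} and let $\delta>0$ be smaller than the radius of $\mathcal B$.
\begin{enumerate}
\item[(i)] There is an absolutely continuous datum $U_0$, smooth for $x\ne0$ and equal to $\bar U$ outside $[0,1]$, such that $\TV U_0<\delta$ and \eqref{sys} has no bounded entropy solution on $[0,T)$ for any $T>0$.
\item[(ii)] The data with no bounded entropy solution on any $[0,T)$ form a residual subset of the ball $\|U_0-\bar U\|_{W^{1,1}(\R)}<\delta$.
\item[(iii)] For every $N$ there is $U_0\in C^\infty(\R)$ with $\|U_0-\bar U\|_{C^N}+\TV U_0<\delta$ which has no bounded entropy solution on $[0,\infty)$.
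\end{enumerate}
\end{theorem}

\begin{remark}
Near a state of $\cO$, global existence for data of small variation follows from \cite{BB}. Thus, for MHD with nonzero longitudinal field, the conclusion of Glimm's theorem holds at a constant state if and only if its transverse field is nonzero.
\end{remark}

\begin{remark}\label{rem-ext}
Two extensions are proved in Section \ref{sec-ext}. First, Theorem \ref{thm2} holds for the full $7\times7$ MHD system of a polytropic gas in Eulerian coordinates. Second, let $\cW$ be real analytic, with $\cW_{vv}\ne\cW_q$ at $\bar U$ if $n=1$. Then \eqref{A} can be replaced by $\Delta\not\equiv0$ in Theorem \ref{thm1}(i) and Theorem \ref{thm2}. The only such materials left out are those whose two transverse speeds coincide identically. The linear wave equation shows that some exception is necessary.
\end{remark}

\begin{remark}
Theorem \ref{thm1} does not depend on any admissibility criterion for shocks. It also rules out a uniform sup norm estimate in terms of the initial variation for every approximation, viscous or numerical, which converges to classical solutions during their lifespan. We do not claim that a single smooth compactly supported datum blows up in amplitude, and we do not exclude unbounded weak solutions.
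\end{remark}

\subsection{Difficulties and ideas of the proof}
The construction has to overcome three obstacles.
\begin{itemize}
\item {\bf Number of waves:} A weak interaction changes the state very little. Many waves are needed, and all of them must fit into data of small variation.
\item {\bf Regularity:} The solution must stay classical, so that every entropy solution agrees with it. Thin genuinely nonlinear waves break too quickly to be placed in the data.
\item {\bf Instability:} A rotational pulse of thickness $\ell$ does not break, but its gradient is of order $1/\ell$, and the usual energy estimate loses a factor $e^{C/\ell}$. Strong oscillations in linearly degenerate fields can indeed be unstable \cite{CGM,Go}.
\end{itemize}
We deal with them as follows.
\begin{itemize}
\item {\bf Sidewise construction:} We prescribe a pulse just before the collision, and solve the equations across the rotational characteristics rather than forward in time. The large gradient is then integrable in the evolution variable, and the estimates are uniform in $\ell$. Coordinates adapted to a linearly degenerate field are familiar from the work of Serre \cite{S} and Corli and Gu\`es \cite{CG}. The exchange of space and time is a device from control theory; see Li and Rao \cite{LR}.
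\item {\bf Monotonicity of the angle:} Inside a thin pulse, the angle $\theta$ obeys to leading order the same scalar $2\pi$-periodic ODE on every characteristic. A pulse which rotates $h$ by less than one turn at the final time therefore does so initially too. Its initial variation is at most a fixed multiple of $\sup|h(0,\cdot)|$, however complicated the solution is in between.
\item {\bf Passage through the collision:} The collision lasts a time $O(\ell)$ and is a regular perturbation problem after rescaling. Under \eqref{B} it emits waves of all the non-rotational families, with both signs. Hence the states reachable from small data form a closed set with no boundary point in $\cO$.
\end{itemize}

Section 2 describes rotational pulses and their collision. Section 3 determines the reachable states, assuming two propositions, and Section 4 deduces Theorems \ref{thm1} and \ref{thm2}. The two propositions are proved in Sections 5 and 6.

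{\bf Notation.} We write $\|\cdot\|_s$ for the $H^s$ norm, taken in $x\in\R$ in Sections 2--5 and in $t$ in Section 6. A \emph{regular solution} on $[0,T]$ is a $C^\infty$ solution of \eqref{sys} on $[0,T]\times\R$ with values in $\cO$, which is constant for large negative $x$ and constant for large positive $x$. Constants $C$ may depend on a given background solution, but never on the parameter which tends to zero.

\section{Rotational Wave Profiles}

\subsection{Two stability lemmas}
System \eqref{sys} is symmetrized by $D^2\eta$, so the local existence and continuation theorems of \cite{K} and \cite[Chapter 2]{M} apply in both time directions. In particular, a regular solution extends to a slightly larger time interval. We use the following standard consequence of this theory.

\begin{lemma}\label{lem-stab}
Let $U^a_\epsilon$ be smooth maps from $[0,T]\times\R$ into a fixed compact subset of $\Omega$, whose derivatives of each order are bounded uniformly in $\epsilon$. Suppose that, for every $s$,
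\[
\|U_{0,\epsilon}-U^a_\epsilon(0)\|_s+\sup_{t\le T}\|\partial_tU^a_\epsilon+\partial_x\cF(U^a_\epsilon)\|_s\le C_s\epsilon .
\]
Then for small $\epsilon$ the system \eqref{sys} has a smooth solution $U_\epsilon$ on $[0,T]$ with datum $U_{0,\epsilon}$, and $\sup_{t\le T}\|U_\epsilon-U^a_\epsilon\|_s\le C_s'\epsilon$ for every $s$.
\end{lemma}

\begin{proof}
Let $E_s$, $s\ge2$, be the $H^s$ norm of $U_\epsilon-U_\epsilon^a$ weighted by $D^2\eta(U_\epsilon)$. As long as $E_2$ is below a fixed small number, the symmetric hyperbolic energy estimate gives $E_s'\le C_s(E_s+\epsilon)$. Gronwall's inequality and the continuation criterion conclude the proof.
\end{proof}

The second lemma is the weak--strong stability theorem of Dafermos and DiPerna; see \cite[Chapter V]{D} and \cite{Di}. It holds for every system with a convex state space and an entropy with positive definite Hessian.

\begin{lemma}\label{lem-ws}
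For every compact convex $K\subset\Omega$ there is $\Lambda>0$ with the following property. If $U$ is a bounded entropy solution and $U'$ is a Lipschitz solution on $[0,T)$, both with values in $K$, then for all $x_0\in\R$, $d>0$ and almost all $t<T$,
\[
\int_{|x-x_0|<d}|U-U'|^2(t,x)\,dx\le C\int_{|x-x_0|<d+\Lambda t}|U_0-U_0'|^2\,dx .
\]
Here $C$ depends only on $K$, $T$ and the Lipschitz constant of $U'$.
\end{lemma}

In particular, smooth solutions have finite speed of propagation.

\subsection{Rotational pulses}
For $\varphi\in\R$ define
\begin{equation}\label{Phi}
\Phi^\pm_\varphi(v,h,u,w)=\big(v,\ e^{i\varphi}h,\ u,\ w\mp c\,(e^{i\varphi}-1)h\big).
\end{equation}
These maps preserve $(v,r)$, hence also $c$ and $\cO$. They form two one-parameter groups, whose generators
\[
R^\pm=(0,\,ih,\,0,\,\mp ich)
\]
are eigenvectors of $D\cF$ with eigenvalues $\pm c$. Since $\nabla W=(\cW_v,mh)$, the function $\Phi^\pm_{\varphi(x\mp ct)}U_*$ is an exact solution for every constant state $U_*$ and every smooth function $\varphi$. The symmetry
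\begin{equation}\label{refl}
(x,F,V)\mapsto(-x,F,-V)
\end{equation}
of \eqref{sys} exchanges the two families.

We fix once and for all a function $f\in C_c^\infty(-1,0)$ which rises monotonically from $0$ to $1$ and then falls monotonically to $0$. For $U_*\in\cO$ and $|\alpha_\pm|\le\pi$, let $\Psi[U_*;\alpha_+,\alpha_-]$ be the classical solution with datum
\begin{equation}\label{Psi}
\Psi(0,x)=\begin{cases}\Phi^+_{\alpha_+f(x)}U_*,&x\le0,\\[1mm] \Phi^-_{\alpha_-f(-x)}U_*,&x\ge0.\end{cases}
\end{equation}
It describes two pulses which are about to collide. If one amplitude is zero, it is a single travelling pulse and is regular for all times.

\subsection{Collision of two pulses}

\begin{lemma}\label{lem-coll}
Assume \eqref{B}. Let $U_*\in\cO$ and let $R$ be any eigenvector of $D\cF(U_*)$ with eigenvalue $\lambda\ne\pm c$. Then there are $t_1>0$, $x_1\in\R$ and $\mu>0$ such that $\Psi=\Psi[U_*;\alpha,\alpha]$ is regular on $[0,t_1]$ for small $\alpha>0$, and
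\[
\Psi(t_1,x_1)=U_*+\mu\alpha^2R+O(\alpha^3).
\]
\end{lemma}

\begin{proof}
Rotating $h$ and $w$ together, we may assume that $h_*=r>0$. Set
\[
P^\pm=\Phi^\pm_{\alpha f(\pm x-ct)}U_*-U_*,\qquad g(t,x)=f(x-ct)f(-x-ct).
\]
The function $g$ is nonnegative, not identically zero, and compactly supported in $\{0<t<1/c\}$. Let $Y$ solve
\[
Y_t+D\cF(U_*)Y_x=-g_x\,D^2\cF(U_*)(R^+,R^-),\qquad Y(0,\cdot)=0.
\]
Each of $U_*+P^\pm$ is an exact solution, and $P^\pm=\alpha f(\pm x-ct)R^\pm+O(\alpha^2)$. By Taylor's formula, $U_*+P^++P^-+\alpha^2Y$ solves \eqref{sys} up to a compactly supported error which is $O(\alpha^3)$ with all derivatives. Its datum is \eqref{Psi}. Hence, by Lemma \ref{lem-stab}, on any fixed time interval $\Psi$ is regular for small $\alpha$ and
\begin{equation}\label{expand}
\Psi=U_*+P^++P^-+\alpha^2Y+O(\alpha^3).
\end{equation}

Let $\xi\in\R^n\times\R\subset\R^n\times\C$ be a unit vector with $Q\xi=\lambda^2\xi$, and let $\mathbf e=(0,1)$ be the radial unit vector. Then $R_\lambda=(\xi,-\lambda\xi)$ and $l_\lambda=\frac12(\xi,-\xi/\lambda)$ are dual right and left eigenvectors of $D\cF(U_*)$. The strain component of both $R^+$ and $R^-$ is $(0,ir)$, and the second derivative of $\nabla W$ in this direction is $r^2(\cW_{vq},r\cW_{qq})=r(Q-m)\mathbf e$. Therefore
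\[
\Gamma:=l_\lambda\cdot D^2\cF(U_*)(R^+,R^-)=\frac{r(\lambda^2-c^2)}{2\lambda}\;\xi\cdot\mathbf e .
\]
By \eqref{B} and \eqref{Q} we have $\xi\cdot\mathbf e\ne0$, so $\Gamma\neq0$.

For $t\ge1/c$, the function $Y$ is a sum of compactly supported travelling waves, one for each characteristic speed. The wave with speed $\lambda$ is
\[
-\Gamma\,g_\lambda'(x-\lambda t)\,R_\lambda,\qquad g_\lambda(x)=\int_\R g(t,x+\lambda t)\,dt .
\]
Since $g_\lambda$ is compactly supported and not identically zero, $g_\lambda'$ takes both signs. Choose $x_2$ so that $-\Gamma g_\lambda'(x_2)R_\lambda=\mu R$ with $\mu>0$. The speeds are distinct, so for large $t_1$ all the other waves in \eqref{expand} vanish at $(t_1,x_1)$, where $x_1=x_2+\lambda t_1$.
\end{proof}

\section{Reachable States}

We measure the datum of a regular solution by the two quantities
\[
\cV(U)=|U(0,-\infty)-\bar U|+\TV U(0,\cdot),\qquad
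\cN(U)=\sup_x|R^\pm(U(0,x))|=\sup_x\big(\sqrt{1+c^2}\,|h|\big)(0,x).
\]
Let $\cR_\delta$ be the set of states $U_*\in\cO$ such that, for every $\epsilon>0$, there is a regular solution $U$ on some interval $[0,T]$ with
\begin{equation}\label{reach}
\cV(U)<\delta+\epsilon,\qquad \cN(U)<\epsilon,\qquad |U(T,0)-U_*|<\epsilon .
\end{equation}
This set is relatively closed in $\cO$. By translation invariance, the point $x=0$ in \eqref{reach} may be replaced by any other point. The main theorems reduce to the following result.

\begin{theorem}[Reachable states]\label{thm-reach}
Assume \eqref{A} and let $\delta>0$ be smaller than the radius of $\mathcal B$. Then $w$ is unbounded on $\cR_\delta$. If \eqref{B} also holds, then $\cR_\delta=\cO$.
\end{theorem}

The proof rests on two propositions, which are established in Sections 5 and 6.

\begin{proposition}[A first reachable state]\label{prop-seed}
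Under \eqref{A}, the set $\cR_\delta$ is nonempty for every $\delta$ as in Theorem \ref{thm-reach}.
\end{proposition}

\begin{proposition}[Insertion of a thin pulse]\label{prop-pulse}
Let $\hat U$ be a regular solution on $[0,T]$ and let $|\alpha|\le\pi$. For all small $\ell>0$ there is a regular solution $U^\ell$ on $[0,T]$ with the following properties.
\begin{enumerate}
\item[(a)] $U^\ell=\hat U$ in a neighborhood of $\{x\ge0\}$, and also for $x\le-C$.
\item[(b)] For all $j\ge0$ and $x\in\R$,
\[
\Big|(\ell\partial_x)^j\Big(U^\ell(T,x)-\Phi^+_{\alpha f(x/\ell)}\hat U(T,x)\Big)\Big|\le C_j\ell .
\]
\item[(c)] $\TV U^\ell(0,\cdot)\le\TV\hat U(0,\cdot)+4\pi\cN(\hat U)+C\ell$ \ and \ $\cN(U^\ell)\le\cN(\hat U)+C\ell$.
\end{enumerate}
\end{proposition}

The constants $C$ and $C_j$ depend on $\hat U$. It is essential that the factor $4\pi$ does not.

\subsection{Passage through the collision}

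\begin{lemma}\label{lem-insert}
Let $\hat U$ be a regular solution on $[0,T]$, let $U_*=\hat U(T,0)$, and suppose that $\Psi=\Psi[U_*;\alpha_+,\alpha_-]$ is regular on $[0,t_1]$. For small $\ell$ there is a regular solution $U^\ell$ on $[0,T+\ell t_1]$ such that
\begin{equation}\label{cost}
\cV(U^\ell)\le\cV(\hat U)+8\pi\cN(\hat U)+C\ell,\qquad \cN(U^\ell)\le\cN(\hat U)+C\ell,
\end{equation}
and $U^\ell(T+\ell t_1,\ell x)\to\Psi(t_1,x)$ for every $x$ as $\ell\to0$.
\end{lemma}

\begin{proof}
For $t\le T$ and $x\le0$, take the solution of Proposition \ref{prop-pulse} with amplitude $\alpha_+$. For $t\le T$ and $x\ge0$, take the solution given by the mirror image of that proposition under \eqref{refl}, with amplitude $\alpha_-$. By (a) the two pieces agree near $x=0$ and have the same end states as $\hat U$. They form a regular solution $U^\ell$ on $[0,T]$, and (c) gives \eqref{cost}.

To continue it, extend $\hat U$ slightly beyond $T$ and put
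\[
U^a(t,x)=\hat U(T+\ell t,\ell x)+\Psi(t,x)-U_*,\qquad 0\le t\le t_1 .
\]
Outside the compact support of $\Psi-U_*$, this is an exact solution. On that support, $U^a-\Psi=O(\ell)$ with all derivatives. Hence $U^a$ stays in a fixed compact subset of $\cO$, and its error in \eqref{sys} is $O(\ell)$ in every $H^s$. By (b), the difference $U^\ell(T,\ell x)-U^a(0,x)$ is $O(\ell)$ with all $x$-derivatives. By (a), it vanishes for $|x|\ge C/\ell$. It is therefore $O(\ell^{1/2})$ in every $H^s$.

Lemma \ref{lem-stab} now gives a regular solution on $[0,t_1]$ with datum $U^\ell(T,\ell x)$, at distance $O(\ell^{1/2})$ from $U^a$. Scaling back, we obtain the extension of $U^\ell$ to $[0,T+\ell t_1]$ and the stated limit. The extension is smooth across $t=T$, because the equation determines all time derivatives from the trace there.
\end{proof}

\subsection{Proof of Theorem \ref{thm-reach}}\leavevmode

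\textbf{Step 1: Invariance.} Let $U_*\in\cR_\delta$ and suppose that $\Psi=\Psi[U_*;\alpha_+,\alpha_-]$ is regular on $[0,t_1]$. We claim that
\begin{equation}\label{inv}
\Psi(t_1,x_1)\in\cR_\delta\qquad\text{for every }x_1\in\R .
\end{equation}
Take a regular solution $\hat U$ satisfying \eqref{reach}, and let $U_*'=\hat U(T,0)$. Apply Lemma \ref{lem-stab} to the approximate solution $\Psi+U_*'-U_*$. It shows that, for small $\epsilon$, the solution $\Psi[U_*';\alpha_+,\alpha_-]$ is regular on $[0,t_1]$ and within $C_\Psi\epsilon$ of $\Psi$, where $C_\Psi$ does not depend on $\hat U$. Now apply Lemma \ref{lem-insert}, choosing $\ell$ small after $\hat U$ has been fixed. We obtain
\[
\cV(U^\ell)<\delta+(1+8\pi)\epsilon,\qquad \cN(U^\ell)<\epsilon,\qquad
|U^\ell(T+\ell t_1,\ell x_1)-\Psi(t_1,x_1)|<(C_\Psi+1)\epsilon .
\]
Since $\epsilon$ is arbitrarily small, \eqref{inv} follows.

\textbf{Step 2: Large velocities.} Applied to single pulses, \eqref{inv} shows that $\cR_\delta$ is invariant under $\Phi^\pm_\alpha$ for $|\alpha|\le\pi$. By \eqref{Phi},
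\[
\Phi^-_\pi\Phi^+_\pi(v,h,u,w)=(v,h,u,w+4ch).
\]
By Proposition \ref{prop-seed}, $\cR_\delta$ contains a state, and $h\ne0$ at that state. Iterating the map above, we see that $w$ is unbounded on $\cR_\delta$.

\textbf{Step 3: All states.} Assume \eqref{B}. For every $U_*\in\cR_\delta$ and every eigenvector $R$ of $D\cF(U_*)$, the set $\cR_\delta$ contains points
\begin{equation}\label{dir}
U_*+\epsilon R+o(\epsilon),\qquad\epsilon\to0+ .
\end{equation}
For multiples of $R^\pm$ this follows from the invariance in Step 2. For the other eigenvectors it follows from \eqref{inv} and Lemma \ref{lem-coll}.

We conclude with the touching ball argument of Bony \cite{Bo}. Suppose that $\cR_\delta\ne\cO$. Since $\cO$ is connected, the nonempty relatively closed set $\cR_\delta$ has a boundary point in $\cO$. A point $U_1\in\cO\setminus\cR_\delta$ close enough to it has a nearest point $U_*$ in $\cR_\delta$. The eigenvectors of $D\cF(U_*)$ span the whole space, so one of them satisfies $R\cdot(U_1-U_*)>0$. Then \eqref{dir} gives points of $\cR_\delta$ which are closer to $U_1$ than $U_*$ is. This is a contradiction. \qed

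\section{Proof of the Main Theorems}

\subsection{Proof of Theorem \ref{thm1}}\label{sec-cut}
We may assume that $\delta$ is small. Theorem \ref{thm-reach}, applied with $\delta/4$, gives a regular solution $U$ with $\cV(U)<\delta/2$ such that $|w(T,0)|>1/\delta$ in case (i), or $|U(T,0)-U_*|<\delta$ in case (ii). It remains to connect its end states $U_\pm$ to $\bar U$.

Let $\zeta\in C_c^\infty(\R)$ equal $1$ on $[-1,1]$ and be monotone on each half line. Put
\[
U^a(t,x)=\bar U+\zeta(\epsilon x)\big(U(t,x)-\bar U\big).
\]
By convexity, $U^a$ stays in a fixed compact subset of $\Omega$. For small $\epsilon$, the solution $U$ is locally constant where $\zeta(\epsilon x)\neq1$. The error of $U^a$ in \eqref{sys} is therefore $O(\epsilon)$ with all derivatives and is supported in a set of length $O(1/\epsilon)$. So it is $O(\epsilon^{1/2})$ in every $H^s$. By Lemma \ref{lem-stab}, the solution with datum $U^a(0,\cdot)$ is smooth on $[0,T]$, and its value at $(T,0)$ tends to $U(T,0)$ as $\epsilon\to0$. Finally,
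\[
\TV U^a(0,\cdot)\le\TV U(0,\cdot)+|U_--\bar U|+|U_+-\bar U|\le2\cV(U)<\delta .
\]
This proves Theorem \ref{thm1}. \qed

\subsection{Proof of Theorem \ref{thm2}}\label{sec-non}
Let $K_1\subset K_2\subset\cdots$ be compact subsets of $\Omega$ whose interiors cover $\Omega$. Given $j$ and $\epsilon>0$, Theorem \ref{thm1}(i) provides a smooth solution $U'$ on some $[0,T]$ with
\[
U_0'-\bar U\in C_c^\infty(\R),\qquad \TV U_0'<\epsilon,\qquad U'(T,0)\notin K_j .
\]
Near $(T,0)$, the values of $U'$ stay at a positive distance from $K_j$. Apply Lemma \ref{lem-ws} with a compact convex set containing $K_j$ and the range of $U'$. We obtain a bounded open interval $J\supset\operatorname{supp}(U_0'-\bar U)$ and a number $\mu>0$ such that
\begin{equation}\label{block}
\|U_0-U_0'\|_{L^2(J)}<\mu\quad\Longrightarrow\quad
\text{$U_0$ has no $K_j$-valued entropy solution on $[0,T)$.}
\end{equation}
We call $(U_0',J,T)$ a block of index $j$. Translations and dilations map blocks to blocks, with a different $\mu$ and the same variation. We may thus make $|J|$ and $T$ as small as we like. Alternatively, we may make finitely many derivatives of $U_0'$ as small as we like.

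(i) For $j\ge1$ choose a block $(U_0^j,J_j,T_j)$ of index $j$ with $\TV U_0^j<2^{-j}\delta$, $J_j\subset(2^{-j},2^{1-j})$ and $T_j<1/j$. Then
\begin{equation}\label{sum}
U_0=\bar U+\sum_{j\ge1}(U_0^j-\bar U)
\end{equation}
has the stated regularity, satisfies $\TV U_0<\delta$, and equals $U_0^j$ on $J_j$. A bounded entropy solution on $[0,T)$ would take values in some $K_j$ with $T_j<T$. This contradicts \eqref{block}.

(ii) Let $\mathcal E_j$ be the set of data in the ball which have a $K_j$-valued entropy solution on $[0,1/j)$. It suffices to show that each $\mathcal E_j$ is nowhere dense. Data with $U_0-\bar U$ compactly supported are dense. To such a datum add $U_0'-\bar U$, where $(U_0',J,T)$ is a block of index $j$ with $T<1/j$ and with $J$ disjoint from that support. This perturbation can be made arbitrarily small in $W^{1,1}$. By \eqref{block}, a $W^{1,1}$ neighborhood of the perturbed datum is disjoint from $\mathcal E_j$.

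(iii) Use \eqref{sum} with blocks satisfying $\|U_0^j-\bar U\|_{C^N}+\TV U_0^j<2^{-j}\delta$, placed on disjoint intervals which tend to $+\infty$. Then $U_0$ is smooth, and \eqref{block} excludes a global solution with values in any $K_j$. \qed

\subsection{Proof of the extensions in Remark \ref{rem-ext}}\label{sec-ext}
The solutions of Theorem \ref{thm1} solve the full MHD system with constant specific entropy $S$. The Eulerian coordinate, defined by the closed form $v\,dx+u\,dt$, is an increasing diffeomorphism of the line at each time. It therefore preserves the range, the total variation and the compactness of supports. The Eulerian conserved quantities are smooth functions of $U$. They range over a convex set, on which the entropy $-\varrho S$ has positive definite Hessian ($\varrho=1/v$ is the density). Section \ref{sec-non} uses nothing else about the system.

Next let $\cW$ be analytic with $\Delta\not\equiv0$. Near $\bar U$ write $\Delta=q^N\Delta_1$ with $\Delta_1(\cdot,0)\not\equiv0$. There are states $\bar U'=(v',0,0,0)$ arbitrarily close to $\bar U$ at which $\Delta_1\ne0$. Near them $Q$ has simple eigenvalues, by the assumption $\cW_{vv}\ne\cW_q$, and $\Delta\neq0$ for $h\neq0$. So \eqref{A} holds at $\bar U'$. Apply Theorem \ref{thm-reach} at $\bar U'$ and perform the cutoff of Section \ref{sec-cut} towards $\bar U$. This adds at most $2|\bar U'-\bar U|$ to the variation. We obtain Theorem \ref{thm1}(i) at $\bar U$, and hence Theorem \ref{thm2}.

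\section{Proof of the Existence of a Reachable State in Proposition \ref{prop-seed}}

Let $\omega$ be smooth and nondecreasing, with $\omega=0$ for $x\le-1$, $\omega=1$ for $x\ge1$, and $\omega'(0)>0$. For $\rho\ge0$ let $U^\rho$ be the solution with datum
\[
(v,h,u,w)(0,x)=(\bar v,\ \rho,\ 0,\ \delta\omega(x)).
\]
On a short interval $[0,T]$, the solution $U^0$ is smooth and takes values in $\mathcal B$. Apply Lemma \ref{lem-stab} to the approximate solution $U^0+(0,\rho,0,0)$. It shows that the same is true of $U^\rho$ for small $\rho$, and that $U^\rho\to U^0$ uniformly with all derivatives. The system is invariant under complex conjugation of $(h,w)$, so by uniqueness $h$ and $w$ remain real.

We claim that $h>0$ when $\rho>0$. The function $h$ solves the linear wave equation
\[
h_{tt}=(mh)_{xx},\qquad h(0,\cdot)=\rho,\qquad h_t(0,\cdot)=\delta\omega'\ge0 .
\]
Its coefficient $m=m(t,x)$ is bounded below by a positive constant and is bounded with all derivatives, uniformly in $\rho$. Riemann's representation formula \cite[Chapter V, \S5]{CH} reads
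\[
h(t,x)=k_-h(0,x_-)+k_+h(0,x_+)+\int_{x_-}^{x_+}\big(k_0h+k_1h_t\big)(0,x')\,dx'.
\]
Here $x_\pm=x+O(t)$ are the feet of the two characteristics through $(t,x)$. Since the Riemann function is smooth and equals $1$ at its pole, the coefficients satisfy
\[
k_\pm=\tfrac12+O(t),\qquad k_0=O(1),\qquad k_1=\frac1{2c(0,x')}+O(t),
\]
uniformly in $x$ and $\rho$. After decreasing $T$, independently of $\rho$, we have $k_1>0$ and hence $h\ge\rho(1-Ct)\ge\rho/2$.

Thus $U^\rho$ is a regular solution for small $\rho>0$, with $\cV(U^\rho)=\delta+\rho$ and $\cN(U^\rho)\le C\rho$. For $\rho=0$ we have $h(0,0)=0$ and $h_t(0,0)>0$. So $U^0(T,0)\in\cO$ if $T$ is small. Since $U^\rho(T,0)\to U^0(T,0)$, this state belongs to $\cR_\delta$. \qed

\section{Proof of the Uniform Estimates for a Thin Pulse in Proposition \ref{prop-pulse}}

We extend $\hat U$ to a regular solution on an interval $I=[-\tau,T+\tau]$ with $\tau>0$. In this section $\|\cdot\|_s$ is the norm of $H^s(I)$.

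\subsection{Characteristic coordinates}
The quantities $z=(v,r,u,w+ch)$ are unchanged by $\Phi^+_\varphi$. Together with $\theta$, they parametrize $\cO$ by a local diffeomorphism $U=\cU(z,\theta)$, where $z$ ranges over an open set $\mathcal Z$ and $\theta\in\R$. This map is $2\pi$-periodic in $\theta$, and
\[
\Phi^+_\varphi\,\cU(z,\theta)=\cU(z,\theta+\varphi),\qquad \partial_\theta\,\cU=R^+,\qquad c=c(z).
\]
Let a dot denote $\partial_t+c\,\partial_x$. Since $(D\cF-c)R^+=0$, smooth solutions with values in $\cO$ are characterized by equations of the form
\[
\dot z+B(z,\theta)z_x=0,\qquad \dot\theta+\beta(z,\theta)z_x=0 .
\]
The eigenvalues of $B$ are the differences between the other characteristic speeds and $c$. They are real, distinct and nonzero. With $M=B^{-1}$ and the row vectors $a=\beta M$, $b=-\nabla c\,M$, the equations become
\begin{equation}\label{char}
z_x=-M\dot z,\qquad \dot\theta=a\,\dot z,
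\end{equation}
and they imply $c_x=b\,\dot z$. If $\Pi_j$ are the spectral projections of $M$, then $S=\sum_j\Pi_j^{\mathsf T}\Pi_j$ is positive definite and $SM$ is symmetric. The functions $M,S,a,b$ are smooth and $2\pi$-periodic in $\theta$.

We label the characteristics of $\hat U$ by
\[
\hat X_t=c(\hat U(t,\hat X)),\qquad \hat X(T,\sigma)=-\sigma,
\]
and write $\hat X_\sigma=-e^{\hat k}$ and $\hat U(t,\hat X(t,\sigma))=\cU(\hat z,\hat\theta)(t,\sigma)$. Let $\gamma(t)=\hat X(t,0)$, so that $\gamma\le0$ on $[0,T]$. By \eqref{char}, the triple $(\hat z,\hat\theta,\hat k)$ solves
\begin{equation}\label{side}
z_\sigma=e^kM(z,\theta)z_t,\qquad \theta_t=a(z,\theta)z_t,\qquad k_t=b(z,\theta)z_t,
\end{equation}
with $\hat k(T,\sigma)=0$. The converse also holds.

\begin{lemma}\label{lem-back}
Let $(z,\theta,k)$ be a smooth solution of \eqref{side} on $[0,T]\times[0,L]$ with $z(t,0)=\hat z(t,0)$. Put $X(t,\sigma)=\gamma(t)-\int_0^\sigma e^{k(t,\sigma')}d\sigma'$. Then $U(t,X(t,\sigma))=\cU(z,\theta)(t,\sigma)$ defines a smooth solution of \eqref{sys} in the region $X(t,L)\le x\le\gamma(t)$.
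\end{lemma}

\begin{proof}
We have $X_\sigma=-e^k<0$ and $\partial_\sigma X_t=-e^kbz_t=\nabla c\cdot z_\sigma$. Since $X_t=c(z)$ at $\sigma=0$, this identity holds everywhere. So $\partial_t$ at fixed $\sigma$ is the dot derivative, and \eqref{side} gives \eqref{char}.
\end{proof}

We now fix $L$. Let $U_-$ be the left end state of $\hat U$, and let $\Lambda$ be the speed in Lemma \ref{lem-ws} for a small closed ball around $U_-$. Choose $x_0$ so that $x_0+\Lambda T+3<\gamma(0)$ and $\hat U=U_-$ for $x\le x_0+\Lambda T+3$. Set $L=|x_0|+\Lambda T+3$. The characteristics $\hat X(\cdot,\sigma)$ with $0<\sigma\le L$ then cover the rectangle $[0,T]\times\{|x-x_0|\le\Lambda T+3\}$.

\subsection{Estimates along the characteristics}
Fix $\kappa>0$ so small that $\hat z(\cdot,\sigma)+y$ stays in a fixed compact subset of $\mathcal Z$ whenever $\|y\|_1\le\kappa$ and $0\le\sigma\le L$. For such $y$ and $\sigma$, and for $\varphi\in\R$, put $z=\hat z(\cdot,\sigma)+y$. Let $\cT(y,\sigma,\varphi)=(\theta,k)$ be the solution on $I$ of
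\begin{equation}\label{ode}
\theta_t=a(z,\theta)z_t,\quad k_t=b(z,\theta)z_t,\qquad \theta(T)=\hat\theta(T,\sigma)+\varphi,\quad k(T)=0 .
\end{equation}
It exists on all of $I$ because $a$ and $b$ are periodic in $\theta$. Note that $\cT(0,\sigma,0)=(\hat\theta,\hat k)(\cdot,\sigma)$. Choose $\chi\in C_c^\infty(-\tau,T+\tau)$ with $\chi=1$ on $[0,T]$, and define
\[
G(y,\sigma,\varphi)=\chi\,e^kM(z,\theta),\qquad \hat G(\sigma)=G(0,\sigma,0).
\]

\begin{lemma}\label{lem-ode}
Let $s\ge1$, $\|y\|_1\le\kappa$, $0\le\sigma\le L$ and $|\varphi|\le\pi$.
\begin{enumerate}
\item[(1)] The maps $\cT$ and $G$ are smooth from $(y,\sigma,\varphi)\in H^s\times\R^2$ into $H^s$. They and their derivatives of each order are bounded as long as $\|y\|_s$ is bounded.
\item[(2)] If $\|y\|_2\le\kappa$, then $\|G(y,\sigma,\varphi)-\hat G(\sigma)\|_s\le C_s(\|y\|_s+|\varphi|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
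(1) The functions $a,b$ are bounded with all derivatives on the range in question, and $z_t$ is bounded in $L^1(I)$. So $(\theta,k)$ is bounded in $L^\infty$, and \eqref{ode} then bounds it successively in $H^1,\dots,H^s$. The derivatives with respect to $(y,\sigma,\varphi)$ solve the variational equations of \eqref{ode}. These are linear ODEs, whose coefficients and sources are bounded in $H^{s-1}$ by induction on the order. Gronwall's inequality bounds their solutions in $L^\infty$, and the equations then bound them in $H^s$. The statement for $G$ follows by composition.

(2) The difference $\vartheta=\cT(y,\sigma,\varphi)-\cT(0,\sigma,0)$ satisfies $\|\vartheta\|_1\le C(\|y\|_1+|\varphi|)$ by (1). By \eqref{ode}, $\vartheta_t$ is a smooth function of $(t,\sigma,y,y_t,\vartheta)$ which vanishes when $(y,y_t,\vartheta)=0$. These arguments are bounded in $L^\infty$, because $\|y\|_2\le\kappa$. Moser's composition estimate therefore gives
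\[
\|\vartheta_t\|_{s-1}\le C_s(\|y\|_s+\|\vartheta\|_{s-1}).
\]
By induction, $\|\vartheta\|_s\le C_s(\|y\|_s+|\varphi|)$. Another application of Moser's estimate gives the bound for $G$.
\end{proof}

\subsection{Estimates across the characteristics}
Let $\varphi_\ell(\sigma)=\alpha f(-\sigma/\ell)$. This function is supported in $(0,\ell)$ and satisfies
\begin{equation}\label{phi}
\int|\varphi_\ell|\,d\sigma\le\pi\ell,\qquad \int|\varphi_\ell'|\,d\sigma\le2\pi .
\end{equation}
We regard $\sigma$ as the evolution variable and consider
\begin{equation}\label{y}
y_\sigma=G(y,\sigma,\varphi_\ell)\,y_t+\big(G(y,\sigma,\varphi_\ell)-\hat G\big)\hat z_t,\qquad y|_{\sigma=0}=0 .
\end{equation}
For $0\le t\le T$ we have $\hat z_\sigma=\hat G\hat z_t$. So if $y$ solves \eqref{y}, then $z=\hat z+y$ and $(\theta,k)=\cT(y,\sigma,\varphi_\ell)$ solve \eqref{side} for these $t$.

\begin{lemma}\label{lem-y}
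For small $\ell$, problem \eqref{y} has a smooth solution on $I\times[0,L]$ which vanishes for $\sigma$ near $0$. For all $j,s\ge0$,
\begin{align}
\|(\ell\partial_\sigma)^jy\|_s&\le C_{j,s}\,\ell &&\text{for }0\le\sigma\le L,\label{in}\\
\|\partial_\sigma^j(y,\theta-\hat\theta,k-\hat k)\|_s&\le C_{j,s}\,\ell &&\text{for }\ell\le\sigma\le L.\label{out}
\end{align}
\end{lemma}

\begin{proof}
\textbf{Step 1: Uniform bounds for an iteration.} Let $y^0=0$. Given $y^\nu$, set $G^\nu=G(y^\nu,\sigma,\varphi_\ell)$ and solve the linear system
\begin{equation}\label{iter}
y^{\nu+1}_\sigma=G^\nu y^{\nu+1}_t+(G^\nu-\hat G)\hat z_t,\qquad y^{\nu+1}|_{\sigma=0}=0 .
\end{equation}
It is symmetrized by the matrix $S^\nu$, which is $S$ evaluated at the functions $(z,\theta)$ associated with $y^\nu$. The coefficient and the source vanish for $t\notin\operatorname{supp}\chi$. Hence so does the solution, and no boundary condition is needed.

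Let $C_*$ bound the $H^1$ norm of the right side of \eqref{iter} whenever $\|y^\nu\|_2,\|y^{\nu+1}\|_2\le\kappa$. By Lemma \ref{lem-ode}, it can be chosen independent of $\ell$. Assume inductively that
\begin{equation}\label{hyp}
\|y^\nu\|_2\le\kappa,\qquad \|y^\nu_\sigma\|_1\le C_*\qquad\text{on }[0,L].
\end{equation}
Then Lemma \ref{lem-ode}(1) gives
\[
\|G^\nu\|_{W^{1,\infty}(I)}+\|S^\nu\|_{W^{1,\infty}(I)}\le C,\qquad \|S^\nu_\sigma\|_{L^\infty(I)}\le C(1+|\varphi_\ell'|).
\]
For $s\ge2$ let $E_s^2=\sum_{j\le s}\int_IS^\nu\partial_t^jy^{\nu+1}\cdot\partial_t^jy^{\nu+1}\,dt$, so that $E_s$ is uniformly equivalent to $\|y^{\nu+1}\|_s$. We differentiate \eqref{iter} in $t$ and integrate by parts, using the symmetry of $S^\nu G^\nu$. The commutators are controlled by
\[
\|[\partial_t^j,\tilde G]y_t\|_0\le C_s\big(\|\tilde G_t\|_{L^\infty}\|y\|_s+\|\tilde G\|_s\|y_t\|_{L^\infty}\big),\qquad j\le s,
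\]
applied to $\tilde G=\hat G$ and to $\tilde G=G^\nu-\hat G$. With Lemma \ref{lem-ode}(2) we obtain
\begin{equation}\label{energy}
\frac{dE_s}{d\sigma}\le C_s(1+|\varphi_\ell'|)E_s+C_s\big(\|y^\nu\|_s+|\varphi_\ell|\big)\big(1+\|y^{\nu+1}\|_2\big).
\end{equation}
For $s=2$, the term containing $\|y^{\nu+1}\|_2$ is at most $CE_2$, by \eqref{hyp}. Gronwall's inequality and \eqref{phi} then give, for $s=2$,
\begin{equation}\label{gron}
\|y^{\nu+1}(\sigma)\|_s\le A_s\ell+A_s\int_0^\sigma\|y^\nu\|_s\,d\sigma',
\end{equation}
with $A_s$ independent of $\ell$ and $\nu$. By induction, $\|y^{\nu+1}(\sigma)\|_2\le A_2\ell e^{A_2\sigma}$. This is at most $\kappa$ for small $\ell$, so \eqref{hyp} holds for $\nu+1$, and hence for all $\nu$. Now $\|y^{\nu+1}\|_2\le\kappa$ in \eqref{energy}, so \eqref{gron} holds for every $s\ge2$. Consequently
\begin{equation}\label{ys}
\|y^\nu(\sigma)\|_s\le A_s\ell\,e^{A_s\sigma}.
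\end{equation}

\textbf{Step 2: Convergence.} The difference $d^\nu=y^{\nu+1}-y^\nu$ solves
\[
d^\nu_\sigma=G^\nu d^\nu_t+(G^\nu-G^{\nu-1})(y^\nu_t+\hat z_t).
\]
By Lemma \ref{lem-ode}(1), the source is bounded in $H^1$ by $C\|d^{\nu-1}\|_1$. The $H^1$ energy estimate gives $\|d^\nu(\sigma)\|_1\le C\int_0^\sigma\|d^{\nu-1}\|_1\,d\sigma'$. Hence $y^\nu$ converges in $C([0,L];H^1)$. By \eqref{ys} and interpolation, it converges in $C([0,L];H^s)$ for every $s$. The limit $y$ solves \eqref{y} and satisfies $\|y\|_s\le C_s\ell$. It vanishes for $\sigma$ near $0$, because all the iterates vanish until $\sigma$ reaches the support of $\varphi_\ell$.

\textbf{Step 3: Derivatives in $\sigma$.} Write \eqref{y} as $y_\sigma=\mathcal G(y,\sigma,\varphi_\ell(\sigma))$. By Lemma \ref{lem-ode}(1), $\mathcal G$ is smooth from $H^{s+1}\times\R^2$ into $H^s$, with derivatives bounded on bounded sets. So $y$ is smooth in $\sigma$. Apply powers of $\ell\partial_\sigma$ to the identity $\ell y_\sigma=\ell\mathcal G$. Since the functions $(\ell\partial_\sigma)^j\varphi_\ell$ are bounded, \eqref{in} follows by induction on $j$.

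For $\sigma\ge\ell$ we have $\varphi_\ell=0$. The maps $\mathcal G(y,\sigma,0)$ and $\cT(y,\sigma,0)-\cT(0,\sigma,0)$ vanish at $y=0$ for every $\sigma$. So the same induction, with $\partial_\sigma$ in place of $\ell\partial_\sigma$, gives \eqref{out}.
\end{proof}

\subsection{Conclusion of the proof}\leavevmode

\textbf{Step 1: Construction of $U^\ell$.} Lemmas \ref{lem-back} and \ref{lem-y} give a smooth solution $U^\ell$ with values in $\cO$ in the region $X(t,L)\le x\le\gamma(t)$, $0\le t\le T$. It coincides with $\hat U$ near $x=\gamma(t)$, and we extend it by $\hat U$ to the right.

Since $k$ is bounded, \eqref{out} gives $X-\hat X=O(\ell)$. By the choice of $x_0$ and $L$, the rectangle $[0,T]\times\{|x-x_0|\le\Lambda T+2\}$ is therefore covered by the curves $X(\cdot,\sigma)$ with $\ell\le\sigma\le L$, and $\cU(\hat z,\hat\theta)=U_-$ at the corresponding points $(t,\sigma)$. By \eqref{out}, $U^\ell-U_-=O(\ell)$ with all derivatives on this rectangle.

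Let $\zeta$ be a cutoff which equals $1$ for $|x-x_0|\le\Lambda T+1$ and is supported in $|x-x_0|<\Lambda T+2$. By Lemma \ref{lem-stab}, the solution with datum $U_-+\zeta(U^\ell(0,\cdot)-U_-)$ exists on $[0,T]$ and differs from $U_-$ by $O(\ell)$ with all derivatives. By Lemma \ref{lem-ws}, it equals $U^\ell$ for $|x-x_0|<1$ and equals $U_-$ for $x\le-C$. We redefine $U^\ell$ to be this solution for $x\le x_0$. The result is a regular solution, and it satisfies (a).

\textbf{Step 2: The final profile.} Since $k(T,\sigma)=0$, we have $X(T,\sigma)=-\sigma$. Hence, for $0\le\sigma\le|x_0|$,
\[
U^\ell(T,-\sigma)=\cU\big(\hat z(T,\sigma)+y(T,\sigma),\ \hat\theta(T,\sigma)+\varphi_\ell(\sigma)\big).
\]
With $y$ replaced by $0$, the right side equals $\Phi^+_{\varphi_\ell(\sigma)}\hat U(T,-\sigma)$. So (b) follows from \eqref{in} for $x_0\le x\le0$, and from Step 1 for the remaining $x$.

\textbf{Step 3: The initial datum.} The length $|R^+|$ depends only on $z$, and $z-\hat z=O(\ell)$. Together with Step 1, this gives $\cN(U^\ell)\le\cN(\hat U)+C\ell$. By \eqref{out} and Step 1, the variation of $U^\ell(0,\cdot)$ outside the layer $0\le\sigma\le\ell$ is at most $\TV\hat U(0,\cdot)+C\ell$. Inside the layer, $|z_\sigma|\le C$ by \eqref{in}. So the variation there is at most
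\begin{equation}\label{layer}
C\ell+\cN(U^\ell)\int_0^\ell|\theta_\sigma(0,\sigma)|\,d\sigma .
\end{equation}

Let $\Theta(\varphi)$ be the value at $t=0$ of the first component of $\cT(0,0,\varphi)$. This is the solution of the scalar equation
\[
\theta_t=a(\hat z(t,0),\theta)\,\hat z_t(t,0),\qquad \theta(T)=\hat\theta(T,0)+\varphi .
\]
Solutions of a scalar ODE do not cross, and the right side is $2\pi$-periodic in $\theta$. Hence $\Theta$ is increasing and $\Theta(\varphi+2\pi)=\Theta(\varphi)+2\pi$. In particular, whatever the background solution,
\[
|\Theta(\alpha)-\Theta(0)|\le2\pi .
\]
For $0\le\sigma\le\ell$ we have $\|y\|_1\le C\ell$ and $\|y_\sigma\|_1\le C$. The chain rule and Lemma \ref{lem-ode}(1) then give
\[
\theta_\sigma(0,\sigma)=\big(\Theta'(\varphi_\ell)+O(\ell)\big)\varphi_\ell'+O(1).
\]
The function $\varphi_\ell$ passes monotonically from $0$ to $\alpha$ and back. Using \eqref{phi}, we conclude that
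\[
\int_0^\ell|\theta_\sigma(0,\sigma)|\,d\sigma\le2|\Theta(\alpha)-\Theta(0)|+C\ell\le4\pi+C\ell .
\]
Inserting this in \eqref{layer} gives (c), and Proposition \ref{prop-pulse} is proved. \qed

\end{document}
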